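# The Birkhoff–Poritsky problem beyond symmetric Euclidean tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bialy and Mironov proved that a centrally symmetric $C^2$ billiard table in the plane is an ellipse if it is integrable between the boundary and an invariant curve of 4-periodic orbits. We extend this in two directions. First, using 3-periodic orbits, we remove the symmetry assumption in the class $C^2$ and prove a stability estimate. Second, we prove the Bialy–Mironov theorem on the sphere, in the hyperbolic plane, and for outer billiards. Both results come from one integral inequality for locally maximizing orbits.

## 1. Results

A *table* is a closed convex $C^2$ curve $\Gamma$ of positive geodesic curvature. We consider Birkhoff billiards in $\mathbb R^2$, $\mathbb S^2$ and $\mathbb H^2$, and outer billiards in $\mathbb R^2$. Each is a twist map $T$ of a cylinder preserving an area $m$.

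An *invariant curve* is always continuous and winds once around the cylinder. A *$q$-periodic curve* is an invariant curve of rotation number $1/q$ consisting of $q$-periodic points. Given such a curve $\alpha$, let $\mathcal A$ be the annulus between $\alpha$ and the boundary component of rotation number $0$.

Let $\mathcal M$ be the union of the *m-orbits*. These are the orbits all of whose finite segments locally maximize length (for outer billiards, locally minimize circumscribed area). The set $\mathcal M$ contains every invariant curve. Hence $\mathcal A\subset\mathcal M$ whenever $\mathcal A$ is foliated by invariant curves.

### Previous results

The Birkhoff–Poritsky conjecture says that integrable tables are ellipses.

- Bialy and Mironov [BM1] proved that a centrally symmetric table in $\mathbb R^2$ with a 4-periodic curve and $\mathcal A\subset\mathcal M$ is an ellipse. Bialy and Tsodikovich [BT1] made this quantitative.
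- In higher regularity there are perturbative results near symmetric tables [KKZ] and near ellipses [ADK, KS, Ko, Hu].
- Two preprints of September 2026 [O] announce the near-boundary conjecture for smooth Birkhoff tables in the plane. I know them only through their citation in [Hu], and do not use them.
- On $\mathbb S^2$, on $\mathbb H^2$, and for outer billiards, rigidity is known if the *whole* phase space is foliated [B2, B3], or if there is a polynomial integral [Gl, GS].

The survey [BM2] asks whether symmetry can be removed from the $C^2$ theorem of [BM1] (§9.1, question 1). It also asks for the outer billiard analogue of that theorem, on either side of the 4-periodic curve (§3, and §9.2, questions 2 and 3).

### New results

Write $h_o(\psi)$ for the support function of a plane table with respect to a point $o$. Let $\mathcal U=\operatorname{span}\{1,\cos2\psi,\sin2\psi\}$. The table is an ellipse centred at $o$ exactly when $h_o^2\in\mathcal U$.

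**Theorem 1.** *Let $\Gamma\subset\mathbb R^2$ be any table whose Birkhoff billiard has a 3-periodic curve.*

*(a) If $\mathcal A\subset\mathcal M$, then $\Gamma$ is an ellipse.*

*(b) If the curvature of $\Gamma$ lies in $[1/\Lambda,\Lambda]$, then*
$$m(\mathcal A\setminus\mathcal M)\ \ge\ c(\Lambda)\min_{o\in\mathbb R^2,\ u\in\mathcal U}\|h_o^2-u\|^2_{H^2(S^1)},\qquad c(\Lambda)>0 .$$

**Theorem 2.** *Let $\Gamma$ be a centrally symmetric table for the Birkhoff billiard in $\mathbb S^2$ or $\mathbb H^2$, or for the outer billiard in $\mathbb R^2$. Suppose there is a 4-periodic curve $\alpha$.*

*(a) If $\mathcal A\subset\mathcal M$, then $\Gamma$ is an ellipse of that geometry.*

*(b) For the outer billiard, $\Gamma$ is also an ellipse if instead every point outside $\alpha$ lies on an invariant curve.*

The periodic curve need not be assumed separately.

**Corollary 3.** *Suppose that every point between the boundary and some invariant curve of rotation number greater than $1/q$ lies on an invariant curve. Then $\Gamma$ is an ellipse. Here $q=3$ for an arbitrary Birkhoff table in $\mathbb R^2$, and $q=4$ for the symmetric tables of Theorem 2.*

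To my knowledge, Theorems 1(b) and 2 are new even for analytic tables. Theorem 1(a) is new in the class $C^2$, in which the question was posed. Its smooth case is covered by the announcement [O]. I do not treat arbitrarily thin collars, and I do not remove the symmetry in Theorem 2.

### Method

We start from the idea of Bialy and Tsodikovich [BT2, BT1]. An orbit is an m-orbit exactly when it has a positive Jacobi field, and this positivity can be transferred to a second system of symplectic coordinates. We then integrate in the manner of Hopf and Bialy [B1], with an arbitrary test function.

For Theorem 1 we use a five-dimensional space of test functions at once. We show that the resulting quadratic form has at most four nonpositive directions. For Theorem 2 we use one logarithmic test function. The corresponding weight, and the use of the Blaschke–Santaló inequality, come from Bialy's work on totally integrable outer billiards [B3].

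We identify $\mathbb R^2$ with $\mathbb C$ and write $a\wedge b=\langle ia,b\rangle$. Derivatives of Lipschitz functions are taken almost everywhere.

## 2. An integral inequality

### 2.1. Facts about twist maps

A state is determined by two points $x_0,x_1$ of $\Gamma$: the ends of a chord, or the two tangency points seen from an exterior point. We lift the parameter to $\mathbb R$, with period $L$. We use two known facts.

**(F1)** (Birkhoff.) An invariant curve is a graph $x_1=f(x_0)$, where $f$ is an increasing bi-Lipschitz homeomorphism.

**(F2)** ([BT1, Theorem 1.1 and §§2.1–2.2]; see also [BT2, Theorem 1.1].) An orbit is an m-orbit if and only if it carries a $dT$-invariant vector field with $dx_n>0$ for all $n$. The lines spanned by these vectors can be chosen to form a measurable invariant line field on $\mathcal M$. The set $\mathcal M$ is closed and invariant, and contains all invariant curves.

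**Lemma 4.** *If $f,g$ are invariant graphs, then so are $\min(f,g)$ and $\max(f,g)$. If $f^q(x)=g^q(x)$, then $f(x)=g(x)$.*

*Proof.* The regions below the two graphs are invariant, hence so are their intersection and their union. If $f(x)<g(x)$, the orbit of $(x,f(x))$ stays on $\min(f,g)$, and that of $(x,g(x))$ stays on $\max(f,g)$. Both maps are strictly increasing, so $f^q(x)<g^q(x)$. ∎

*Proof of Corollary 3 from the theorems.* Fix $x_0$. The function $x_q-x_0-L$ is negative near the boundary and positive on the given curve, so it has a zero between them. Any such zero lies on an invariant graph and is therefore $q$-periodic. By Lemma 4 there is exactly one zero for each $x_0$. The zeros thus form a compact invariant graph, which is a $q$-periodic curve. By (F2), $\mathcal A\subset\mathcal M$. ∎

### 2.2. The second coordinate system

**Birkhoff billiards.** Model the surface of curvature $K\in\{0,\pm1\}$ by $K|w|^2+w_3^2=1$, with $(w,w_3)\in\mathbb R^2\times\mathbb R$. Place the table in $\{w_3>0\}$, around the point $(0,1)$. If the table is symmetric, we take this point to be its centre.

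An oriented geodesic $\{\langle z,w\rangle=pw_3\}$ is represented by $\ell=(z,p)$ with
$$|z|^2+Kp^2=1 .$$
Put $\varphi=\arg z$. The invariant area is $|d\varphi\wedge dp|$. In the projective chart $w/w_3$, the geodesic is a straight line with normal direction $\varphi$.

Let $n(\psi)$ be the tangent geodesic of $\Gamma$, where $\psi$ is the integral of the geodesic curvature. By the Frenet equations, $n'$ is the normal geodesic, and so $n$ is $C^2$. The incoming and outgoing geodesics of a reflection with angle $\delta$ are
$$\ell_\mp=n\cos\delta\mp n'\sin\delta. \tag{1}$$
On a 3- or 4-periodic curve we have $\delta<\pi/2$, because $2\delta$ is an exterior angle of a convex polygon.

**Outer billiards.** Put the origin at the centre of the table. Parametrize $\Gamma$ by $\gamma(x)$ with $\gamma\wedge\gamma'=1$. A state is an exterior point $z$, and we put $\varphi=\arg z$, $p=-|z|^2/2$. The incoming and outgoing states of a reflection are
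$$z_\mp=\gamma(x)\mp t\gamma'(x),\qquad t>0. \tag{2}$$

**Lemma 5.** *A tangent vector with $dx_0>0$ and $dx_1>0$ has $d\varphi>0$.*

*Proof.* If both ends of a chord of a plane convex curve move counterclockwise, then the chord turns counterclockwise. Applied in the projective chart, this settles the Birkhoff case.

For the outer billiard write $z=\gamma(x_0)+t_0\gamma'(x_0)=\gamma(x_1)-t_1\gamma'(x_1)$. Positive curvature gives $\gamma'(x_0)\wedge dz>0>\gamma'(x_1)\wedge dz$. Since the origin is inside the table, $z$ is a positive combination of $\gamma'(x_0)$ and $-\gamma'(x_1)$. Hence $z\wedge dz>0$. ∎

### 2.3. The inequality

Let $\Omega$ be the annulus of reflections whose states lie in $\mathcal A$. In the coordinates $(\psi,\delta)$ or $(x,t)$, it is the region under a Lipschitz graph, which we also call $\alpha$. The incoming and outgoing states define diffeomorphisms $\ell_\mp:\Omega\to\mathcal A$, and $T=\ell_+\circ\ell_-^{-1}$.

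For a function $P$ of the state, write $P_\pm=P\circ\ell_\pm$. The functions $\varphi_\pm,p_\pm$ are $C^1$ on $\overline\Omega$. In each application we shall check that
$$d\varphi_-\wedge d\varphi_+>0\quad\text{on }\overline\Omega, \tag{3}$$
relative to the orientation $d\psi\wedge d\delta$ or $dx\wedge dt$. Let $\partial_-,\partial_+$ be the partial derivatives in the local coordinates $(\varphi_-,\varphi_+)$. For smooth $P(\varphi,p)$ define
$$Y=P_+-P_-,\qquad \Theta_P=\partial_-Y\,\partial_+Y\;d\varphi_-\wedge d\varphi_+\;+\;dP_-\wedge dP_+ .$$

**Proposition 6.** *Assume (3). Then $\Theta_P=\rho_P\,dm$, where $\rho_P$ is the continuous function (4) below, and $\int_{\mathcal A\cap\mathcal M}\rho_P\,dm\le0$. Consequently*
$$\mathcal E(P):=\int_\Omega\Theta_P\ \le\ \max|\rho_P|\cdot m(\mathcal A\setminus\mathcal M).$$
*The same holds for an annulus between two invariant curves.*

*Proof.* Area preservation says that $\partial_-p_+=-\partial_+p_-=:\sigma$. This function does not vanish in $\Omega$. Changing the sign of $p$ if necessary, assume $\sigma>0$. Then $dm=\sigma\,d\varphi_-\wedge d\varphi_+$.

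Put $F=\partial P/\partial p$. We have $\partial_-P_+=\sigma F_+$ and $\partial_+P_-=-\sigma F_-$. The coefficient of $d\varphi_-\wedge d\varphi_+$ in $\Theta_P$ is
$$\partial_-P_+\,\partial_+P_++\partial_-P_-\,\partial_+P_--2\,\partial_-P_+\,\partial_+P_-=\sigma\rho_P,$$
where
$$\rho_P=F_+\partial_+P_+-F_-\partial_-P_-+2\sigma F_-F_+ . \tag{4}$$

By (F2) and Lemma 5, $\mathcal M$ carries a measurable invariant line field $dp=\omega\,d\varphi$ along which $\nu=d\varphi_+/d\varphi_-$ is positive. Thus
$$\omega_-=\partial_-p_--\sigma\nu,\qquad \omega_+=\partial_+p_++\sigma/\nu .$$
On $\mathcal A\cap\mathcal M$, the first equation bounds $\omega$ from above and the second bounds it from below. So $R=F\cdot(\partial P/\partial\varphi+\omega F)$ is bounded there.

The second factor of $R$ is $dP/d\varphi$ along the line field. Hence
$$R_+-R_-=F_+\Big(\partial_+P_++\frac{\sigma F_+}{\nu}\Big)-F_-\big(\partial_-P_--\sigma\nu F_-\big)=\rho_P+\frac{\sigma}{\nu}(F_+-\nu F_-)^2 .$$
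The left side has integral zero over the invariant set $\mathcal A\cap\mathcal M$. This proves the claim. ∎

Line integrals over $\alpha$ are taken in the direction of increasing boundary parameter. Since $P_-=P_+$ on the lower boundary of $\Omega$, Stokes' formula gives
$$\int_\Omega dP_-\wedge dP_+=\oint_\alpha P_+\,dP_- . \tag{5}$$

## 3. Proof of Theorem 1

Here $n=(\cos\psi,\sin\psi,h)$, where $h$ is the support function, and $\varphi_\pm=\psi\pm\delta$. So (3) holds. Put
$$\theta=\varphi_-+\varphi_+=2\psi,\qquad D=\varphi_+-\varphi_-=2\delta,\qquad e=\exp(i\theta).$$
We use the test functions
$$P=\kappa p^2+p\langle b,e^{i\varphi}\rangle+\langle b_2,e^{2i\varphi}\rangle,\qquad \kappa\in\mathbb R,\quad b,b_2\in\mathbb C. \tag{6}$$
They are quadratic forms in $\ell$. Therefore (1) gives
$$Y=v\sin D,\qquad v=\frac{d}{d\psi}P(n(\psi)).$$
Since $\partial_\pm=\partial_\theta\pm\partial_D$ and $d\varphi_-\wedge d\varphi_+=\frac12d\theta\wedge dD$, integrating in $D$ and using (5) gives
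$$2\mathcal E(P)=\oint_\alpha\big[a\,v_\theta^2-(a+\sin D\cos D)\,v^2\big]d\theta+\oint_\alpha Y\,d(P_-+P_+), \tag{7}$$
where
$$a=\int_0^D\sin^2\beta\,d\beta=\tfrac12(D-\sin D\cos D).$$
For the rest of this section, all functions are restricted to $\alpha$.

### 3.1. The circle of triangles

The orbits in $\alpha$ are triangles. Parametrize them by $t\in[0,f(0)]$, with vertices $\psi_j=f^{j-1}(t)$ for $j=1,2,3$. The two endpoints give the same triangle, so the triangles form a circle $\mathbb T$. A subscript $j$, read modulo 3, denotes the value at vertex $j$. In §§3.1–3.2, a prime denotes $d/dt$.

Let $u_j$ be the angular velocity of the side opposite vertex $j$. It is positive by Lemma 5, and
$$\theta_j'=u_{j-1}+u_{j+1},\qquad D_j'=u_{j-1}-u_{j+1},\qquad \int_{\mathbb T}(u_1+u_2+u_3)\,dt=2\pi. \tag{8}$$
By (F1), each $\theta'_j$ is bounded above and below by positive constants.

Put $s_j=\sin D_j>0$. We have $\sum D_j=2\pi$ and $\theta_{j+1}-\theta_j\equiv-D_{j+2}\pmod{2\pi}$. Thus
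$$e_j\wedge e_{j+1}=-s_{j+2},\qquad\langle e_j,e_{j+1}\rangle=\cos D_{j+2}. \tag{9}$$
Sum the identity $2i\sin(rD)e^{ir\theta}=e^{2ir\varphi_+}-e^{2ir\varphi_-}$ over the three vertices, for $r=1,2$. The right side telescopes, so
$$\sum s_je_j=0,\qquad\sum s_j\cos D_j\;e_j^2=0. \tag{10}$$

Likewise $\sum s_jv_j=\sum Y_j=0$. By (9) and (10), there is therefore a unique Lipschitz loop $\zeta:\mathbb T\to\mathbb C$ such that
$$v_j=\langle\zeta,e_j\rangle,\qquad j=1,2,3.$$
It depends linearly on $P$. Define
$$H=\sum_j\frac{a_j}{\theta_j'}\,e_je_j^{\mathsf T},\qquad B(\zeta)=\int_{\mathbb T}\langle H\zeta',\zeta'\rangle\,dt,\qquad A(\zeta)=\int_{\mathbb T}\zeta\wedge\zeta'\,dt .$$
The real $2\times2$ matrix $H$ is bounded and uniformly positive definite.

**Lemma 7.** $2\mathcal E(P)=B(\zeta)-\pi A(\zeta)$.

*Proof.* Regard $\zeta$ as a $T$-invariant function on $\alpha$. Write
$$\zeta\bar e=v+iw,\qquad\zeta_\theta\,\bar e=\xi+i\eta .$$
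Then $v_\theta=\xi+w$, $w_\theta=\eta-v$ and $\zeta\wedge\zeta_\theta=v\eta-w\xi$. Since $da=\sin^2D\,dD$, the first integrand of (7) equals
$$d(avw)+a\xi^2d\theta-a\,\zeta\wedge d\zeta-v^2\sin D\cos D\,d\theta-vw\sin^2D\,dD .$$

By the definition of $\zeta$, the quantity $C=P-\langle\zeta,e^{2i\varphi}/2i\rangle$ has the same value on the three sides of a triangle. Hence $P_-+P_+=2C-w\cos D$. Moreover $\oint Y\,dC=0$, because $\sum Y_j=0$. So the second integrand of (7) may be replaced by
$$-v\sin D\;d(w\cos D)=vw\sin^2D\,dD-(v\eta-v^2)\sin D\cos D\,d\theta .$$
Adding the two expressions gives
$$2\mathcal E=\oint_\alpha \big(a\xi^2d\theta-a\,\zeta\wedge d\zeta-v\eta\sin D\cos D\,d\theta\big).$$

The first term integrates to $B(\zeta)$. For the other two, use
$$v\eta\,d\theta=\tfrac12\zeta\wedge d\zeta+\tfrac12\operatorname{Im}(\bar e^{\,2}\zeta\,d\zeta)$$
and sum over the three vertices. The terms containing $\bar e^{\,2}$ cancel by (10). The coefficient of $-\zeta\wedge d\zeta$ is $\sum(a_j+\frac12s_j\cos D_j)=\frac12\sum D_j=\pi$. ∎

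### 3.2. The index bound

Let $\mathcal H$ be the space $H^1(\mathbb T,\mathbb R^2)$ modulo constants. Put
$$g_j=a_{j+1}s_{j-1}^2+a_{j-1}s_{j+1}^2,\qquad\varepsilon=\frac1{4\pi}\min_{j,t}\,g_j(D_j-s_j)>0 .$$

**Proposition 8.** *On a subspace of $\mathcal H$ of codimension at most two,*
$$B-\pi A\ge\frac{\varepsilon}{\pi+\varepsilon}\,B .$$

The main step is a bound on winding numbers.

**Lemma 9.** *Let $0<\tau\le\pi+\varepsilon$. Every nonzero solution $y:\mathbb T\to\mathbb C$ of*
$$y'=\tau\,iH^{-1}y \tag{11}$$
*winds exactly once around the origin.*

*Proof.* Since $y\wedge y'=\tau\langle H^{-1}y,y\rangle>0$, the winding number is at least one. We show that it is less than two. Put
$$G=\sum a_je_je_j^{\mathsf T},\qquad Z=G^{-1}y,\qquad X_j=\langle Z,e_j\rangle,\qquad\Delta=\det G,\qquad\Pi=s_1s_2s_3 .$$
The matrix $G$ is Lipschitz and positive definite on $\mathbb T$. So $\langle Z,y\rangle>0$, and $Z$ has the same winding number as $y$.

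By (9), (10) and the triangle identity $\sum\sin2D_j=-4\Pi$, we have
$$\langle G(ie_j),ie_j\rangle=g_j,\qquad\sum a_jg_j=2\Delta,\qquad\operatorname{tr}G=\pi+\Pi,\qquad\sum s_jX_j=0 .$$
Differentiating $y=GZ$ gives
$$\Delta\;Z\wedge Z'=GZ\wedge GZ'=\tau\langle H^{-1}y,y\rangle-GZ\wedge G'Z. \tag{12}$$
We treat three contributions to the right side.

*The term with $H^{-1}$.* Since $y=\sum a_jX_je_j$,
$$\langle H^{-1}y,y\rangle=\max_{V\in\mathbb R^2}\sum_ja_j\Big(2X_j\langle e_j,V\rangle-\frac{\langle e_j,V\rangle^2}{\theta_j'}\Big)\le\sum_ja_jX_j^2\theta_j' .$$

*The rotation of the $e_j$.* Its contribution to $G'Z$ is $\sum a_j\theta_j'\big(X_j\,ie_j+\langle Z,ie_j\rangle e_j\big)$. Compute the $j$-th wedge product in the frame $(e_j,ie_j)$. The contribution to $-GZ\wedge G'Z$ is then
$$\sum_ja_j\theta_j'\big(g_j|Z|^2-(\pi+\Pi)X_j^2\big).$$

*The variation of the $a_j$.* We have $a_j'=s_j^2D_j'$. By (8), the coefficient of $u_1$ in this part of $G'Z$ is $s_2^2X_2e_2-s_3^2X_3e_3$. By (9), the corresponding coefficient in $-GZ\wedge G'Z$ is
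$$s_2^2X_2(a_1s_3X_1-a_3s_1X_3)-s_3^2X_3(a_2s_1X_2-a_1s_2X_1)=-a_1\Pi X_1^2-s_1g_1X_2X_3 .$$
The coefficients of $u_2$ and $u_3$ follow by cyclic permutation.

Substituting these three contributions in (12), we get
$$\Delta\;Z\wedge Z'\le(\tau-\pi)\sum_ja_jX_j^2\theta_j'+\sum_ju_j\big(2\Delta|Z|^2-S_j\big), \tag{13}$$
where
$$S_1=a_1g_1|Z|^2+a_1\Pi X_1^2+\big[\Pi(a_2X_2^2+a_3X_3^2)+s_1g_1X_2X_3\big],$$
and $S_2,S_3$ are defined cyclically. The bracket factors as
$$s_1(s_2X_2+s_3X_3)(a_2s_3X_2+a_3s_2X_3)=-s_1^2\,(a_2s_3X_1X_2+a_3s_2X_1X_3).$$
Since $D_1+D_3>\pi$, (9) gives
$$X_1X_2\le\frac{1+\cos D_3}2|Z|^2=\frac{s_3}2\cot\frac{D_3}2\,|Z|^2\le\frac{s_3}2\tan\frac{D_1}2\,|Z|^2 .$$
The same bound holds with the indices 2 and 3 exchanged. Therefore
$$S_1\ge g_1\Big(a_1-\frac{s_1^2}2\tan\frac{D_1}2\Big)|Z|^2=\frac{g_1}2(D_1-s_1)|Z|^2\ge2\pi\varepsilon|Z|^2,$$
and likewise for $S_2$ and $S_3$.

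As $a_j\le\pi/2$, the first term on the right of (13) is at most $\pi\varepsilon|Z|^2\sum u_j$. Hence
$$(\arg Z)'<2(u_1+u_2+u_3).$$
By (8), $\arg Z$ increases by less than $4\pi$ over $\mathbb T$. ∎

*Proof of Proposition 8.* The form $B$ defines an equivalent Hilbert norm on $\mathcal H$, and $A$ is a compact quadratic form. Consider an eigenvector $\zeta$ of $A$ relative to $B$ with eigenvalue $1/\tau>0$. It satisfies $H\zeta'=\tau i\zeta+\text{const}$. So $y=H\zeta'$ is a nonzero periodic solution of (11), and $y$ determines $\zeta\in\mathcal H$.

It suffices to show that the values $\tau\in(0,\pi+\varepsilon]$ arising in this way have total multiplicity at most two. Indeed, on the orthogonal complement of their eigenspaces we have $A\le B/(\pi+\varepsilon)$.

We use the classical oscillation argument. Let $\Phi_\tau(\beta)$ be the increase of $\arg y$ over one period, for the solution of (11) starting at $e^{i\beta}$. The angle satisfies $\beta'=\tau\langle H^{-1}e^{i\beta},e^{i\beta}\rangle$. So $\Phi_\tau(\beta)$ is strictly increasing in $\tau$.

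At each of the values $\tau$ in question, $\Phi_\tau-2\pi$ has a zero, by Lemma 9. The monodromy lies in $SL_2(\mathbb R)$ and has eigenvalue 1, so it is the identity or a shear.

- If it is the identity, then $\Phi_\tau\equiv2\pi$. By monotonicity there is no other such value of $\tau$, and the multiplicity is at most two.
- If it is a shear, the multiplicity is one. The function $\Phi_\tau-2\pi$ has just one zero modulo $\pi$, so it does not change sign. By monotonicity, $\tau$ is the largest or the smallest of the values in question.

So the total multiplicity is at most two. ∎

### 3.3. Conclusion

The parameters $(\kappa,b)$ in (6) range over $\mathbb R^3$. Changing $b_2$ adds an arbitrary constant to $\zeta$. We can therefore choose $P$ so that $\kappa^2+|b|^2=1$, the class of $\zeta$ lies in the subspace of Proposition 8, and $\zeta(0)=0$.

Put $\mu=m(\mathcal A\setminus\mathcal M)$. Proposition 6, Lemma 7 and Proposition 8 give
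$$\frac{\varepsilon}{\pi+\varepsilon}B(\zeta)\le2\max|\rho_P|\cdot\mu. \tag{14}$$

**Part (a).** If $\mu=0$, then $\zeta\equiv0$. So $v\equiv0$, and $P(n(\psi))$ is constant. Subtracting that constant times $|z|^2$ from $P$, we obtain a nonzero quadratic form that vanishes on all tangent lines of $\Gamma$. It is nondegenerate, since at most two tangent lines pass through any point of the projective plane. Hence the dual curve of $\Gamma$ is a conic, and $\Gamma$ is an ellipse.

**Part (b).** Below, $c$ and $C$ denote positive constants depending only on $\Lambda$. The origin is inside $\Gamma$, so $\|h\|_{C^2}\le C$.

We first bound the angles. By Blaschke's rolling theorems, a chord meeting $\Gamma$ at angle $\delta$ has length between $2\Lambda^{-1}\sin\delta$ and $2\Lambda\sin\delta$. The angles $\delta_j$ are less than $\pi/2$ and sum to $\pi$, so two of them are at least $\pi/4$. Hence all three sides have length in $[\sqrt2/\Lambda,2\Lambda]$, and so all $\delta_j\ge c$. The largest interior angle of the triangle thus lies in $[\pi/3,\pi-c]$. By the law of sines, all $s_j\ge c$.

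It follows that $\varepsilon\ge c$ and $|b_2|\le C$, and then $|\rho_P|\le C$ by (4). So (14) gives
$$\oint_\alpha\xi^2d\theta\le CB(\zeta)\le C\mu .$$
By (9), $|d\zeta|\le C\sum|\xi_j|\,d\theta_j$. Since $\zeta(0)=0$, we get $\max|\zeta|\le C\sqrt\mu$. From $v_\theta=\xi+w$ we then obtain $\|v\|_{H^1}\le C\sqrt\mu$. Integrating, we find $u\in\mathcal U$ with
$$\|\kappa h^2+h\langle b,e^{i\psi}\rangle-u\|_{H^2}\le C\sqrt\mu. \tag{15}$$

Subtract the values of this function at $\psi$ and $\psi+\pi$. The width $h(\psi)+h(\psi+\pi)$ is at least $2/\Lambda$, so $|b|\le C(|\kappa|+\sqrt\mu)$. Hence either $\mu\ge c$ or $|\kappa|\ge c$.

In the first case the estimate in (b) follows from $\|h^2\|_{H^2}\le C$. In the second, put $o=-b/(2\kappa)$. Then $h_o^2\equiv h^2+h\langle b,e^{i\psi}\rangle/\kappa$ modulo $\mathcal U$, and dividing (15) by $\kappa$ gives the estimate. ∎

## 4. Proof of Theorem 2

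### 4.1. A common plane model

For $K=\pm1$, let $\gamma$ be the $z$-component of the curve $n$ of tangent geodesics. In the projective chart the table has positive curvature, so $\gamma\wedge d\gamma>0$ and $\gamma$ winds once around the origin. For the outer billiard, $\gamma$ is the table itself.

In all three cases $\gamma$ is a closed, star-shaped $C^2$ plane curve, symmetric about the origin. Parametrize it so that $\gamma\wedge\gamma'=1$, where now a prime denotes $d/dx$. Then $\gamma''=-k\gamma$ with $k$ continuous. Equations (1) and (2) both take the form
$$z_\pm=c\,(\gamma\pm t\gamma'),\qquad c>0. \tag{16}$$
For Birkhoff billiards, $c=\cos\delta$ and $t=(dx/d\psi)\tan\delta$. For outer billiards, $c=1$.

The half-turn acts by $x\mapsto x+L/2$ and maps $\alpha$ to a 4-periodic curve. By Lemma 4 it preserves $\alpha$. So $f^2-L/2$ is an increasing involution of $\mathbb R$, hence the identity. Thus on $\alpha$,
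$$\text{the reflection }(z_-,z_+)\text{ is followed by }(z_+,-z_-). \tag{17}$$

Mark the data of the following reflection by a tilde. By (16) and (17),
$$\tilde c\,\tilde\gamma=ct\,\gamma',\qquad\tilde c\,\tilde t\,\tilde\gamma'=-c\,\gamma .$$
Put $\lambda=ct/\tilde c$. Since $\tilde\gamma\wedge\tilde\gamma'=1$, we get $\tilde\gamma=\lambda\gamma'$, $\tilde\gamma'=-\gamma/\lambda$ and $t\tilde t=\lambda^2$. (This says that $\gamma$ is a Radon curve, as is known in the outer billiard case [BM2].) Differentiating along $\alpha$,
$$d\tilde x=\tilde\gamma\wedge d\tilde\gamma=\lambda^2k\,dx,\qquad\tilde k\,d\tilde x=\tilde\gamma'\wedge d\tilde\gamma'=\lambda^{-2}dx .$$
Since $f$ is increasing and bi-Lipschitz, the first equation shows that $k>0$. So $\gamma$ is convex. The two equations also give
$$\sqrt{\tilde k}\,d\tilde x=\sqrt k\,dx,\qquad\big(t\sqrt k\big)\big(\tilde t\sqrt{\tilde k}\big)=1. \tag{18}$$

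Put $N=1+kt^2>0$. From (16),
$$d\varphi_\pm=\frac{N\,dx\pm dt}{|\gamma\pm t\gamma'|^2}. \tag{19}$$
So (3) holds.

### 4.2. The logarithmic test function

Take $P=\log|z|$. It equals $\frac12\log(1-Kp^2)$ or $\frac12\log(-2p)$, and is smooth on $\overline{\mathcal A}$. As before, write $D=\varphi_+-\varphi_-\in(0,\pi)$ and $\theta=\varphi_-+\varphi_+$.

**Lemma 10.** *Over the region under a positive Lipschitz graph $t=t(x)$,*
$$\int\Theta_P=\oint\big(\tfrac12D\,d\theta+Y\,d\log\sin D+P_+dP_-\big)-\oint2\sqrt k\,\arctan(t\sqrt k)\,dx, \tag{20}$$
*where the line integrals are taken along the graph.*

*Proof.* Put $r=\gamma'/\gamma\in\mathbb C$, so that $r'=-k-r^2$. The factor $c$ cancels from
$$W:=Y+iD=\log\frac{z_+}{z_-}=\log\frac{1+tr}{1-tr}.$$
We have $tr=\tanh(W/2)$ and $\theta=2\arg\gamma-2\operatorname{Im}\log\cosh(W/2)$. Differentiation gives
$$tW_t=\sinh W,\qquad tW_x=2-N(1+\cosh W).$$
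With $Q=\cosh Y\cos D$, it follows that
$$\begin{aligned}
tY_x&=2-N-NQ,&\quad tY_t&=\sinh Y\cos D,\\
tD_x&=-N\sinh Y\sin D,& tD_t&=\cosh Y\sin D,\\
t\theta_x&=N\cosh Y\sin D,& t\theta_t&=-\sinh Y\sin D .
\end{aligned}$$

By (19), $\partial_-Y\,\partial_+Y\,d\varphi_-\wedge d\varphi_+=\frac12(Y_x^2/N-NY_t^2)\,dx\wedge dt$. Write $\varpi=dx\wedge dt/(2t^2)$. Substituting the derivatives gives
$$\begin{aligned}
\partial_-Y\,\partial_+Y\,d\varphi_-\wedge d\varphi_+&=\big[(2-N)^2/N-2(2-N)Q+N\cos^2D\big]\varpi,\\
\tfrac12\,dD\wedge d\theta&=-N\sin^2D\;\varpi,\\
dY\wedge d\log\sin D&=\big[2(2-N)Q-2N\cos^2D\big]\varpi .
\end{aligned}\tag{21}$$
The sum of the three right sides is
$$\big[(2-N)^2/N-N\big]\varpi=-\frac{2k}{1+kt^2}\,dx\wedge dt .$$
Now integrate, using Stokes' formula and (5). The lower boundary contributes nothing, because $\frac12D\theta_x+YD_x\cot D=O(t)$ as $t\to0$. ∎

### 4.3. Conclusion

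We evaluate (20) on $\alpha$. The map $T$ preserves the orientation of $\alpha$, and by (17) it acts by
$$(D,\theta,Y,P_-,P_+)\mapsto(\pi-D,\ \theta+\pi,\ -Y,\ P_+,\ P_-).$$
Average each line integral with its image under $T$. Since $\oint d\theta=4\pi$, this gives
$$\oint\tfrac12D\,d\theta=\pi^2,\qquad\oint Y\,d\log\sin D=0,\qquad\oint P_+dP_-=0 .$$
By (18), the arctangents at consecutive reflections add up to $\pi/2$. So the last integral in (20) is $\frac\pi2\oint\sqrt k\,dx$, and
$$\mathcal E(P)=\frac\pi2\Big(2\pi-\oint\sqrt k\,dx\Big). \tag{22}$$

Let $\mathcal B$ be the symmetric convex body bounded by $\gamma$. The curve $\gamma'$ bounds the polar body $\mathcal B^\circ$, rotated by a right angle. Hence $\oint dx=2|\mathcal B|$ and $\oint k\,dx=\oint\gamma'\wedge d\gamma'=2|\mathcal B^\circ|$. The Cauchy–Schwarz inequality and the Blaschke–Santaló inequality $|\mathcal B||\mathcal B^\circ|\le\pi^2$ give
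$$\oint\sqrt k\,dx\le2\sqrt{|\mathcal B||\mathcal B^\circ|}\le2\pi. \tag{23}$$
If equality holds throughout, then $k$ is constant, and so $\gamma$ is an ellipse centred at the origin.

**Part (a).** Proposition 6 gives $\mathcal E(P)\le0$. By (22), equality holds in (23). This finishes the proof for outer billiards.

For $K=\pm1$, write the ellipse $\gamma$ as $\{q_0(z)=1\}$, with $q_0$ a quadratic form. All tangent geodesics of $\Gamma$ satisfy the nontrivial homogeneous equation
$$q_0(z)=|z|^2+Kp^2 .$$
As in §3.3, $\Gamma$ is a conic in the projective chart. So it is a spherical or hyperbolic ellipse.

**Part (b).** Here $c=1$, so $P_-+P_+=\log(2t/\sin D)$. Using $dP_-\wedge dP_+=\frac12d(P_-+P_+)\wedge dY$ and (21), we find
$$\Theta_P=-\frac{kt}{N}\,Y_x\;dx\wedge dt .$$
Since $Y=\log|\gamma'+\gamma/t|-\log|\gamma'-\gamma/t|$, both $Y$ and $Y_x$ are $O(1/t)$ as $t\to\infty$. Thus $\Theta_P$ is absolutely integrable on the whole phase space.

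Apply (20) to the graphs $t=\text{const}$ and let $t\to\infty$. Then $D\to\pi$ and $Y\to0$ uniformly. The $x$-derivatives of $\theta$, $P_\pm$ and $\log\sin D$ stay bounded, and $\oint P_+dP_-=\oint Y\,dP_-$. So the integral of $\Theta_P$ over the whole phase space is $\pi\big(2\pi-\oint\sqrt k\,dx\big)$. By (22), its integral over the exterior of $\alpha$ is
$$\frac\pi2\Big(2\pi-\oint\sqrt k\,dx\Big).$$

By the hypothesis, compactness and Lemma 4, there are invariant graphs above every level $t=\text{const}$: take the maximum of finitely many invariant graphs. Proposition 6 applies to the annuli between $\alpha$ and these graphs, and these annuli exhaust the exterior of $\alpha$. So the last displayed quantity is nonpositive. Equality again holds in (23), and $\Gamma$ is an ellipse. ∎

## References

[ADK] A. Avila, J. De Simoi, V. Kaloshin, *An integrable deformation of an ellipse of small eccentricity is an ellipse*, Ann. of Math. 184 (2016).

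[B1] M. Bialy, *Convex billiards and a theorem by E. Hopf*, Math. Z. 214 (1993).

[B2] M. Bialy, *Hopf rigidity for convex billiards on the hemisphere and hyperbolic plane*, Discrete Contin. Dyn. Syst. 33 (2013).

[B3] M. Bialy, *Integrable outer billiards and rigidity*, J. Mod. Dyn. 20 (2024).

[BM1] M. Bialy, A. E. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022).

[BM2] M. Bialy, A. E. Mironov, *Integrable billiards and related topics*, arXiv:2510.03790.

[BT1] M. Bialy, D. Tsodikovich, *Locally maximising orbits for the non-standard generating function of convex billiards and applications*, Nonlinearity 36 (2023); arXiv:2203.15552.

[BT2] M. Bialy, D. Tsodikovich, *Locally maximizing orbits for multi-dimensional twist maps and Birkhoff billiards*, arXiv preprint, April 2023.

[Gl] A. Glutsyuk, *On polynomially integrable Birkhoff billiards on surfaces of constant curvature*, J. Eur. Math. Soc. 23 (2021).

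[GS] A. Glutsyuk, E. Shustin, *On polynomially integrable planar outer billiards and curves with symmetry property*, Math. Ann. 372 (2018).

[Hu] G. Huang, *Interior caustics and rigidity near noncircular ellipses*, arXiv:2610.24848.

[KKZ] V. Kaloshin, C. E. Koudjinan, K. Zhang, *Birkhoff conjecture for nearly centrally symmetric domains*, Geom. Funct. Anal. 34 (2024).

[Ko] I. Koval, *Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse*, arXiv:2111.12171.

[KS] V. Kaloshin, A. Sorrentino, *On the local Birkhoff conjecture for convex billiards*, Ann. of Math. 188 (2018).

[O] OpenAI, *Continuous phase foliations create analytic caustic collars* and *Rigidity of smooth billiards with a continuous caustic collar*, preprints, 24 September 2026.
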